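\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Entire solutions of the elliptic sine-Gordon equation]{Classification of bounded entire solutions of the elliptic sine-Gordon equation in the plane}
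\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all bounded entire solutions of $\Delta u+\sin u=0$ in the plane, the Allen-Cahn equation with potential $1+\cos u$. Nothing is assumed on the Morse index, the energy or the behavior at infinity. Modulo multiples of $2\pi$, the solutions form a set homeomorphic to a closed ball of $L^\infty$ of the circle with the weak-$*$ topology, and the multiple-end solutions correspond to two-valued step functions. The proof descends along a chain of B\"acklund transformations through complex-valued solutions, as Mu\~noz and Palacios \cite{MP} did for perturbed breathers. Here, however, the solutions are large and the chain is in general infinite. Our results remove the finite Morse index hypothesis from the classification of Liu and Wei \cite{LW}, and show that every bounded solution is a limit of multiple-end solutions.
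\end{abstract}
\maketitle

\section{Introduction and Main results}

\subsection{The model}
We study real-valued classical solutions of the elliptic sine-Gordon equation (SG)
\begin{equation}\label{sg}
\Delta u+\sin u=0\qquad\text{in }\R^2 .
\end{equation}
This is the Allen-Cahn equation $\Delta u=W'(u)$ for the potential $W(u)=1+\cos u$, with energy
\[
E(u;\Omega)=\int_\Omega \Big(\frac12|\nabla u|^2+W(u)\Big),\qquad E_R(u):=E(u;B_R(0)).
\]
This particular potential matters in geometry. Chodosh and Mantoulidis \cite{CM} used the entire solutions of \eqref{sg} to prove that the $p$-widths of a closed surface are attained by unions of closed geodesics.

By Modica's inequality, a bounded solution that touches a well of $W$ is constant (Theorem \ref{modica} below). After adding a multiple of $2\pi$, every bounded solution therefore belongs to
\[
\cS:=\{u\in C^2(\R^2)\ :\ u\text{ solves \eqref{sg}},\ |u|\le\pi\}.
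\]
We give $\cS$ the topology of locally uniform convergence. By elliptic estimates $\cS$ is compact, and convergence in $\cS$ implies local convergence of all derivatives.

\medskip
\emph{Notation:} We identify $(x,y)$ with $z=x+iy$, and write $\D$ for the open unit disc and $\T$ for its boundary. We put
\[
\pa:=\pa_x-i\pa_y,\qquad \db:=\pa_x+i\pa_y,\qquad\text{so that }\pa\db=\Delta .
\]

\subsection{Entire solutions}
Besides the vacua $u\equiv\pm\pi$, the set $\cS$ contains the following solutions.

\begin{enumerate}
\item The \emph{kinks} $H(e\cdot z-b)$, with $|e|=1$, $b\in\R$ and $H(s):=2\arcsin(\tanh s)$.

\smallskip
\item The \emph{multiple-end solutions}. For $N\ge1$, we say that $u\in\cS$ has $2N$ ends if every unit vector $\nu$ has a conical neighborhood in which, for some $\delta>0$ and $b\in\R$,
\begin{equation}\label{ends}
u=\pm\pi+O(e^{-\delta|z|})\qquad\text{or}\qquad u=\pm H(\nu^\perp\cdot z-b)+O(e^{-\delta|z|}),
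\end{equation}
and the second case occurs for exactly $2N$ vectors $\nu$. See \cite{dKP} for this class.

\smallskip
\item Solutions of \emph{infinite Morse index}, such as $u\equiv0$, periodic patterns and radial oscillating solutions. The Morse index is the supremum of the dimensions of the subspaces of $C_c^\infty(\R^2)$ on which $\int|\nabla\varphi|^2-\varphi^2\cos u$ is negative definite.
\end{enumerate}

\subsection{Main results}
Our aim is to describe the whole of $\cS$. The description uses the B\"acklund transformation (BT) of \eqref{sg} with a complex parameter $\la$:
\begin{equation}\label{bt}
\pa(v-u)=2\la\sin\Big(\frac{v+u}2\Big),\qquad
\la\,\db(v+u)=-2\sin\Big(\frac{v-u}2\Big).
\end{equation}
Let $\cB$ be the set of real-valued $\xi\in L^\infty(\R/2\pi\Z)$ with $\|\xi\|_\infty\le\pi$, endowed with the weak-$*$ topology.

\begin{thm}[Classification of bounded entire solutions]\label{MT1}
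For every $u\in\cS$ there is a unique smooth function $v:\R^2\times\D\to\C$, holomorphic in $\la\in\D$, which solves \eqref{bt} and satisfies $v(\cdot,0)=u$. One has $|\re v|\le\pi$, so that
\[
\xi_u(\theta):=\lim_{r\uparrow1}\re v(0,-re^{-i\theta})
\]
exists for almost every $\theta$. Moreover:
\begin{enumerate}
\item The map $u\mapsto\xi_u$ is a homeomorphism from $\cS$ onto $\cB$.
\item The solution $u$ has $2N$ ends if and only if $\xi_u$ is a step function with values $\pm\pi$ and exactly $2N$ jumps.
\end{enumerate}
\end{thm}

\begin{rem}
Theorem \ref{MT1} is a nonlinear version of the Poisson representation of bounded harmonic functions. For instance, the expansion $v=u-2\la\db u+O(\la^2)$ gives
\[
u(0)=\frac1{2\pi}\int_0^{2\pi}\xi_u\,d\theta,\qquad
\nabla u(0)=\frac1{2\pi}\int_0^{2\pi}\xi_u(\theta)(\cos\theta,\sin\theta)\,d\theta .
\]
The kink $H(x)$ corresponds to $\pi\operatorname{sign}(\cos\theta)$. The map commutes with rotations, so constant functions $\xi$ correspond to radial solutions.
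\end{rem}

The classification of bounded entire solutions of Allen-Cahn equations goes back to the conjecture of De Giorgi. In the plane, monotone or stable solutions are one-dimensional \cite{GG,AC}. Multiple-end solutions were constructed in \cite{DFP,dKPW}, and their moduli spaces were studied in \cite{dKP,KLP}. Wang and Wei \cite{WW} proved that a solution of finite Morse index has finitely many ends.

The closest result to ours is due to Liu and Wei \cite{LW}. By inverse scattering, they showed that all multiple-end solutions of \eqref{sg} belong to an explicit family. Together with \cite{WW}, this classifies the solutions of finite Morse index. Inverse scattering needs the asymptotics \eqref{ends}, and these are not available for a general element of $\cS$. For infinite index there are constructions of special solutions, see e.g.\ \cite{KLW}, but we know of no earlier classification for any smooth double-well potential. Theorem \ref{MT1} gives one for $W=1+\cos u$. The proof depends on integrability, and we claim nothing for other potentials.

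\medskip
Our method comes from the work of Mu\~noz and Palacios \cite{MP} on the hyperbolic SG equation, which builds on \cite{AM}. They descend from a perturbed breather to a neighborhood of the vacuum by two BT, passing through a complex-valued solution. They then ascend again, fixing one constant at each step, and they deduce from uniqueness that the result of the double transformation is real.

We follow this scheme within the \emph{complex} SG equation
\begin{equation}\label{csg}
\Delta\psi+\frac{\bar\psi\,(\psi_x^2+\psi_y^2)}{1-|\psi|^2}+\psi(1-|\psi|^2)=0,\qquad|\psi|<1 .
\end{equation}
For real $\psi=\sin(u/2)$ with $|u|<\pi$, equation \eqref{csg} is exactly \eqref{sg}. It has two mutually inverse BT,
\begin{equation}\label{pm}
\psi^+:=-\frac{\db\psi}{1-|\psi|^2},\qquad\psi^-:=\frac{\pa\psi}{1-|\psi|^2}.
\end{equation}
These transformations, and their link with the Ablowitz-Ladik lattice \cite{AL}, are known from the work of Vekslerchik \cite{V1,V2} and of Barashenkov and Pelinovsky \cite{BP}, where they serve to produce explicit solutions.

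The difficulty is that $\psi^\pm$ may leave the unit disc, in which case the descent breaks down. For solutions on a bounded domain this does happen. In \cite{MP} each descent is controlled by the Implicit Function Theorem near an explicit profile, but here there is no profile and no small parameter. Our main observation is that an \emph{entire} solution can never leave the closed disc under \eqref{pm}. Hence the descent either reaches a vacuum, that is, a constant of modulus one, or continues forever. See Fig.~\ref{fig}.

\begin{figure}[h]
\[
\begin{array}{ccccccccc}
u&\longleftrightarrow&\al_0=\sin(u/2)&\xrightarrow{\ \mathrm{BT}\ }&\al_1&\xrightarrow{\ \mathrm{BT}\ }&\al_2&\xrightarrow{\ \mathrm{BT}\ }&\cdots\\[1mm]
&&\big\updownarrow&&\big\updownarrow&&\big\updownarrow&&\\[1mm]
\xi_u&\longleftrightarrow&\big(\ a_0&,&a_1&,&a_2&,&\cdots\ \big)
\end{array}
\]
\caption{Scheme of the proof. One goes down by evaluating at the origin, $a_n=\al_n(0)$. One goes up by solving a lattice system for all the $\al_n$ at once.}\label{fig}
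\end{figure}

We call a sequence $(a_n)_{n\in I}$ in $\overline\D$ \emph{admissible} if $I\subset\Z$ is a finite or infinite interval containing $0$, $|a_0|<1$, and $|a_n|=1$ exactly when $n$ is an endpoint of $I$. A \emph{Schur sequence} of length $N\in\{0,1,\dots,\infty\}$ consists of numbers $a_n\in\D$ for $0\le n<N$, followed by a last term $a_N\in\T$ if $N$ is finite.

\begin{thm}[B\"acklund coordinates]\label{MT2}
Let $\psi:\R^2\to\D$ be a smooth solution of \eqref{csg}. Put $\al_0=\psi$, and define $\al_{n+1}=\al_n^+$ for $n\ge0$ and $\al_{n-1}=\al_n^-$ for $n\le0$, as long as $|\al_n|<1$ on $\R^2$.
\begin{enumerate}
\item Each $\al_n$ is either an entire solution of \eqref{csg} with values in $\D$, or a constant of modulus one.
\item The map $\psi\mapsto(a_n):=(\al_n(0))$ is a bijection from the set of all entire solutions of \eqref{csg} onto the set of admissible sequences.
\item The solution $\psi$ is real-valued if and only if $I=-I$ and
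\begin{equation}\label{sym}
a_{-n}=(-1)^n\,\bar a_n\qquad\text{for all }n.
\end{equation}
\end{enumerate}
Consequently, with $\al_0=\sin(u/2)$, the map $u\mapsto(\al_n(0))_{n\ge0}$ is a bijection from $\cS$ onto the set of Schur sequences with real first term.
\end{thm}

We write $N(u)$ for the length of the sequence of $u$. Thus $N(u)=0$ only for $u\equiv\pm\pi$. Since $\al_n$ is an explicit function of $u$ and its derivatives up to order $n$, we obtain a sharp pointwise estimate at every order.

\begin{cor}[Higher order Modica inequalities]\label{MT3}
Let $u\in\cS$ and let $n$ be an integer with $1\le n\le N(u)$. Then $|\al_n|\le1$ on $\R^2$, and equality holds at some point if and only if $u$ has $2n$ ends.
\end{cor}

If $u=H(d)$, then $\al_1=-\db d$, and the cases $n=1,2$ read
\[
|\nabla d|\le1,\qquad \big((d_{xx}-d_{yy})^2+4d_{xy}^2\big)^{1/2}\le1-|\nabla d|^2 .
\]
The first is the inequality of Modica \cite{Mo1}, whose equality case is in \cite{CGS}. The next consequence says that the explicit solutions approximate all the others, and very quickly.

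\begin{cor}[Density of multiple-end solutions]\label{MT4}
Let $u\in\cS$ and let $N$ be an integer with $1\le N\le N(u)$. There is a solution $u_N$ with $2N$ ends such that
\begin{equation}\label{approx}
\Big|\sin\frac{u(z)}2-\sin\frac{u_N(z)}2\Big|\le\frac{2\,(3|z|)^N}{N!}\qquad\text{for all }z\in\R^2 .
\end{equation}
Multiple-end solutions are dense in $\cS$. Those with $2N$ ends form a set homeomorphic to $\T\times\R^{2N-1}$.
\end{cor}

Finally, Theorem \ref{MT2} produces solutions of infinite index with prescribed features.

\begin{cor}[Slowly growing and random solutions]\label{MT5}
\leavevmode
\begin{enumerate}
\item Let $g:[1,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is $u\in\cS$ of infinite Morse index with $E_R(u)\le17Rg(R)$ for all $R\ge1$.
\item Let $\beta>0$ and let $a_0,a_1,\dots$ be independent random variables. Suppose that $a_0$ has density proportional to $(1-a^2)^{\beta/2-1}$ on $(-1,1)$, and that the others have density proportional to $(1-|a|^2)^{\beta-1}$ on $\D$. Then the law of the corresponding solution is invariant under all isometries of the plane, and its support is the whole of $\cS$.
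\end{enumerate}
\end{cor}

The measures in (2) are a symmetric version of the known invariant product measures of the Ablowitz-Ladik lattice, see \cite{GM}. Theorem \ref{MT1} also has relatives in one-dimensional spectral theory: Marchenko's description of the closure of the reflectionless potentials \cite{Ma}, and the trace formula of Gesztesy and Simon \cite{GS}, from which we borrow the letter $\xi$.

\subsection*{Organization of this article}
Section \ref{S2} collects algebraic identities and the results quoted from the literature. Section \ref{S3} contains the descent, and Section \ref{S4} the ascent. Theorem \ref{MT2} is proved in Section \ref{S5}. Section \ref{S6} identifies the solutions whose descent is finite. Theorem \ref{MT1} and the corollaries are proved in Section \ref{S7}. Two computations are left to the appendices.

\section{Preliminaries}\label{S2}

\subsection{B\"acklund transformations}
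We will often use that $\pa\bar f=\overline{\db f}$, and that $|\pa f|=|\db f|=|\nabla f|$ when $f$ is real. The identities of this subsection are essentially those of \cite{V1,V2,BP}. We prove them in order to fix the normalization.

\begin{lem}\label{Lbt}
Let $\psi:\R^2\to\D$ be smooth. Then \eqref{csg} is equivalent to each of the equations
\begin{equation}\label{first}
\pa\psi^+=(1-|\psi^+|^2)\psi,\qquad\qquad \db\psi^-=-(1-|\psi^-|^2)\psi .
\end{equation}
If $\psi$ solves \eqref{csg} and $|\psi^+|<1$, then $\psi^+$ solves \eqref{csg} and $(\psi^+)^-=\psi$. The same holds with the signs $+$ and $-$ exchanged.
\end{lem}

\begin{proof}
Put $\rho=1-|\psi|^2$, $a=\psi^-$ and $c=\psi^+$. Then $\pa\rho=\rho(\psi\bar c-\bar\psi a)$ and $\psi_x^2+\psi_y^2=\pa\psi\,\db\psi=-\rho^2ac$. We expand $\Delta\psi$ once as $\pa(-\rho c)$ and once as $\db(\rho a)$. The left side of \eqref{csg} becomes
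\[
\Delta\psi-\rho\bar\psi ac+\rho\psi=-\rho\big(\pa c-(1-|c|^2)\psi\big)=\rho\big(\db a+(1-|a|^2)\psi\big).
\]
This proves the equivalence. If $|c|<1$, the first equation in \eqref{first} says that $c^-=\psi$. The definition of $c$ is then the second equation in \eqref{first} with $c$ in place of $\psi$, so $c$ solves \eqref{csg}. The other case is symmetric.
\end{proof}

\begin{defn}[B\"acklund chain]
A \emph{chain} is a family $(\al_n)_{n\in\Z}$ of smooth functions $\R^2\to\overline\D$ such that
\begin{equation}\label{chain}
\pa\al_n=\rho_n\al_{n-1},\qquad\db\al_n=-\rho_n\al_{n+1},\qquad\text{where }\rho_n:=1-|\al_n|^2 .
\end{equation}
\end{defn}

From \eqref{chain} we get
\begin{equation}\label{rho}
\pa\rho_n=\rho_n(\al_n\bar\al_{n+1}-\al_{n-1}\bar\al_n).
\end{equation}
Hence either $\rho_n>0$ everywhere, or $\rho_n\equiv0$ and $\al_n$ is constant. In the first case we divide \eqref{rho} by $\rho_n$ and apply $\db$. This gives the two-dimensional Toda equation
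\begin{equation}\label{toda}
\Delta\log\rho_n=|\al_n|^2(\rho_{n+1}+\rho_{n-1})-\rho_n(|\al_{n+1}|^2+|\al_{n-1}|^2)=\rho_{n+1}-2\rho_n+\rho_{n-1}.
\end{equation}
Direct substitution shows that if $(\al_n)$ is a chain, then so are
\begin{equation}\label{symm}
(-1)^n\bar\al_{-n}(z),\qquad e^{in\phi}\al_n(e^{-i\phi}z)\quad(\phi\in\R),\qquad\overline{\al_n(\bar z)} .
\end{equation}

\subsection{Schur functions}
A Schur function is a holomorphic map $f:\D\to\overline\D$. Its parameters $\gamma_n$ are defined by $f_0=f$ and
\begin{equation}\label{schur}
\gamma_n=f_n(0),\qquad f_n=\frac{\gamma_n+\la f_{n+1}}{1+\bar\gamma_n\la f_{n+1}},
\end{equation}
and the algorithm stops when $|\gamma_n|=1$. The following facts are classical, see \cite[Chapters 1--3]{Si}.

\begin{thm}[Schur, Geronimus, Szeg\H o]\label{Tschur}
\leavevmode
\begin{enumerate}
\item The map $f\mapsto(\gamma_n)$ is a bijection from Schur functions onto Schur sequences. The length is $N<\infty$ exactly when $f$ is a Blaschke product of degree $N$.
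\item Let $f$ be a Blaschke product of degree $M-1$. Then
\[
\frac{1+\la f}{1-\la f}=\sum_{j=1}^M\mu_j\frac{\la_j+\la}{\la_j-\la},
\]
where $\la_1,\dots,\la_M\in\T$ are the distinct roots of $\la f=1$, and $\mu_j>0$. Put $c_k=\sum_j\mu_j\la_j^k$, $D_0=1$ and $D_k=\det(c_{p-q})_{0\le p,q<k}$. Then
\[
1-|\gamma_{k-1}|^2=\frac{D_{k+1}D_{k-1}}{D_k^2}\qquad\text{for }1\le k<M.
\]
\end{enumerate}
\end{thm}

Given a chain, we let $f_n(z,\cdot)$ be the Schur function with parameters $\al_n(z),\al_{n+1}(z),\dots$, stopped at the first term of modulus one. The next lemma is the Lax pair of \eqref{chain} in Riccati form.

\begin{lem}\label{Lric}
The functions $f_n$ are smooth on $\R^2\times\D$, and
\begin{equation}\label{ric}
\pa f_n=(\al_{n-1}+\la f_n)(1-\bar\al_nf_n),\qquad
\la\,\db f_n=-(f_n-\al_n)(1+\la\bar\al_{n-1}f_n).
\end{equation}
\end{lem}

\begin{proof}
The computation is in Appendix \ref{AppA}.
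\end{proof}

\subsection{Known results on entire solutions}

\begin{thm}[Modica \cite{Mo1,Mo2}]\label{modica}
Let $u$ be a bounded solution of \eqref{sg}. Then $|\nabla u|^2\le2W(u)$, and $u$ is constant if $W(u)$ vanishes somewhere. For every $z_0$, the function $r\mapsto r^{-1}E(u;B_r(z_0))$ is nondecreasing.
\end{thm}

If $u$ has $2N$ ends, then $\int_{B_R}W(u)=8NR+o(R)$, because $\int_\R W(H)=4$. Theorem \ref{modica} then gives
\begin{equation}\label{linear}
E_R(u)\le16NR\qquad\text{for all }R>0 .
\end{equation}
The next result is needed only for the statement on the Morse index in Corollary \ref{MT5}.

\begin{thm}[Wang-Wei \cite{WW}, see also \cite{LW}]\label{index}
If $u\in\cS$ has finite Morse index, then $E_R(u)=O(R)$ as $R\to\infty$.
\end{thm}

\section{Descent of entire solutions}\label{S3}

\subsection{Statement}
The whole classification rests on the following estimate. It requires no a priori bound on $\nabla\psi$ and no lower bound on $1-|\psi|^2$, and this is what allows us to iterate it.

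\begin{prop}[Descent]\label{Pdesc}
Let $\psi:\R^2\to\D$ be a smooth solution of \eqref{csg}. Then either $|\psi^+|<1$ everywhere, or $\psi^+$ is a constant of modulus one. The same alternative holds for $\psi^-$.
\end{prop}

\subsection{Proof of Proposition \ref{Pdesc}}
The function $\bar\psi$ also solves \eqref{csg}, and $(\bar\psi)^+=-\overline{\psi^-}$. So it suffices to consider $c:=\psi^+$. Put $\rho=1-|\psi|^2$ and $\sigma=|c|^2-1$.

\medskip
{\bf Step 1. An equation for $\sigma$.} By Lemma \ref{Lbt} we have $\pa c=-\sigma\psi$. Hence
\[
\Delta c=\db(-\sigma\psi)=-\psi\,\db\sigma+\sigma\rho c .
\]
Since $\Delta|c|^2=|\pa c|^2+|\db c|^2+2\re(\bar c\,\Delta c)$, we find
\begin{equation}\label{sigma}
\Delta\sigma+2\re(\bar c\,\psi\,\db\sigma)=\sigma^2|\psi|^2+|\db c|^2+2\rho\,\sigma(1+\sigma).
\end{equation}
Now $|\psi|<1$ and $|\psi|^2+2\rho\ge1$. Therefore
\begin{equation}\label{KO}
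\Delta\sigma+2\sqrt{1+\sigma}\,|\nabla\sigma|\ge\sigma^2\qquad\text{on }\{\sigma>0\}.
\end{equation}

\medskip
{\bf Step 2. Proof that $\sigma\le0$.} We use an argument of Keller-Osserman type. Suppose that $\sigma(z_0)>0$. For $R\ge1$ let $\eta=1-|z-z_0|^2/R^2$, and let $M\ge\sigma(z_0)$ be the maximum of $\eta^2\sigma$ over $\overline{B_R(z_0)}$. It is attained at an interior point where $\sigma>0$.

At that point the gradient of $\log(\eta^2\sigma)$ vanishes and its Laplacian is nonpositive. Since $|\nabla\eta|\le2/R$ and $\Delta\eta=-4/R^2$, we get there
\[
\frac{|\nabla\sigma|}\sigma=\frac{2|\nabla\eta|}\eta\le\frac4{R\eta},\qquad
\frac{\Delta\sigma}\sigma\le\frac{6|\nabla\eta|^2}{\eta^2}-\frac{2\Delta\eta}\eta\le\frac{32}{R^2\eta^2}.
\]
We insert these bounds in \eqref{KO} and multiply by $\eta^2/\sigma$. The result is
\[
M\le\frac{32}{R^2}+\frac8R\sqrt{\eta^2+M}\le\frac{40}R\sqrt{1+M}.
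\]
The function $t\mapsto t/\sqrt{1+t}$ is increasing, so $\sigma(z_0)/\sqrt{1+\sigma(z_0)}\le40/R$. Letting $R\to\infty$ gives a contradiction.

\medskip
{\bf Step 3. The alternative.} We now know that $|c|\le1$. By \eqref{sigma}, the function $r=-\sigma\ge0$ satisfies
\[
\Delta r+2\re(\bar c\,\psi\,\db r)-2r\le0 .
\]
This is a linear inequality with bounded coefficients. By the strong maximum principle, either $r>0$ everywhere or $r\equiv0$. In the second case $\pa c=0$, and \eqref{sigma} gives $\db c=0$. Thus $c$ is a constant of modulus one. \qed

\section{B\"acklund chains: inverse dynamics}\label{S4}

An infinite descent has no vacuum from which to start the ascent. We therefore solve all the equations \eqref{chain} together, as a pair of ordinary differential equations in $\ell^\infty(\Z)$.

\begin{prop}[Ascent]\label{Pasc}
For every $a\in\overline\D{}^{\,\Z}$ there is a unique chain with $\al_n(0)=a_n$ for all $n$. If $\al$ and $\al'$ are the chains with data $a$ and $a'$, then for every $N\ge1$ and $z\in\R^2$,
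\begin{equation}\label{LR}
|\al_0(z)-\al_0'(z)|\le\sum_{k=0}^{N-1}\frac{(3|z|)^k}{k!}\max_{|n|\le k}|a_n-a_n'|+\frac{2\,(3|z|)^N}{N!}.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1. Existence.} The system \eqref{chain} can be written as $\pa_x\al=X(\al)$, $\pa_y\al=Y(\al)$, where
\[
X(\al)_n=\tfrac12\rho_n(\al_{n-1}-\al_{n+1}),\qquad Y(\al)_n=\tfrac i2\rho_n(\al_{n-1}+\al_{n+1}).
\]
These are smooth polynomial vector fields on the real Banach space $\ell^\infty(\Z;\C)$. Along their integral curves each $\rho_n$ solves a homogeneous linear equation, so it keeps its sign. The closed unit ball is therefore invariant, and on it both flows exist for all times.

The two fields commute. To see this, regard $\pa=X-iY$ and $\db=X+iY$ as derivations acting on polynomials in the variables $\al_n,\bar\al_n$. By \eqref{chain} and \eqref{rho},
\[
\pa(-\rho_n\al_{n+1})=-\rho_n(\al_n-\bar\al_n\al_{n-1}\al_{n+1})=\db(\rho_n\al_{n-1}).
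\]
Thus $\pa\db\al_n=\db\pa\al_n$ for all $n$, which means $[X,Y]=0$.

Define $\al(x,y)=e^{yY}e^{xX}a$. Then $\pa_y\al=Y(\al)$. The function $Z=\pa_x\al-X(\al)$ vanishes at $y=0$ and solves $\pa_yZ=DY(\al)Z$. Hence $Z\equiv0$, and $\al$ is a chain.

\medskip
{\bf Step 2. Proof of \eqref{LR} and uniqueness.} Fix $e\in\T$. Every chain satisfies
\[
\frac d{dr}\al_n(re)=\tfrac12\rho_n(e\,\al_{n-1}-\bar e\,\al_{n+1}).
\]
Given two chains, let $\delta_k(r)=\max_{|n|\le k}|\al_n(re)-\al_n'(re)|$. Since $|\rho_n-\rho_n'|\le2|\al_n-\al_n'|$, we have
\[
\delta_k(r)\le\delta_k(0)+3\int_0^r\delta_{k+1}(s)\,ds .
\]
Iterating $N$ times and using $\delta_N\le2$ gives \eqref{LR}. If $a=a'$, we let $N\to\infty$ and obtain $\al_0=\al_0'$. A shift of the index gives $\al_n=\al_n'$ for all $n$.
\end{proof}

\section{Real-valued solutions. Proof of Theorem \ref{MT2}}\label{S5}

Part (1) follows by induction from Proposition \ref{Pdesc} and Lemma \ref{Lbt}. In particular the sequence $(\al_n(0))_{n\in I}$ is admissible.

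We turn to (2). If $I\ne\Z$, put $\al_n\equiv1$ for $n\notin I$. The resulting family is a chain. Indeed, \eqref{chain} holds by Lemma \ref{Lbt} when $|\al_n|<1$, and it is trivial when $\al_n$ is a constant of modulus one. By the uniqueness in Proposition \ref{Pasc}, the sequence determines $\psi$.

Conversely, take an admissible sequence and extend it in any way to an element of $\overline\D{}^{\,\Z}$. Let $\al$ be its chain. By \eqref{rho}, $\al_n$ takes values in $\D$ if $|a_n|<1$, and is constant if $|a_n|=1$. In the first case \eqref{chain} says that $\al_{n\pm1}=\al_n^\pm$. Since $\pa\al_1=\rho_1\al_0$, Lemma \ref{Lbt} shows that $\psi=\al_0$ solves \eqref{csg}. Its sequence is the given one. This proves (2).

For (3), note that $(\bar\psi)^\pm=-\overline{\psi^\mp}$ and $(-\psi)^\pm=-\psi^\pm$. Hence the sequence of $\bar\psi$ is $((-1)^n\bar a_{-n})_{n\in-I}$. By (2), $\psi=\bar\psi$ if and only if the two sequences coincide, which is \eqref{sym}.

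Finally, an element $u\not\equiv\pm\pi$ of $\cS$ satisfies $|u|<\pi$. So $u\mapsto\sin(u/2)$ is a bijection from $\cS\setminus\{\pm\pi\}$ onto the real entire solutions of \eqref{csg}. A sequence satisfying \eqref{sym} is determined by its terms with $n\ge0$, and the only constraint on these is $a_0\in\R$. The vacua correspond to the two sequences $a_0=\pm1$ of length zero. \qed

\begin{rem}\label{RU}
Take any $a=(a_n)_{n\ge0}$ with $a_0\in[-1,1]$ and $a_n\in\overline\D$, extend it by \eqref{sym}, and let $\al$ be its chain. By the proof above, $\cU(a):=2\arcsin\al_0$ is the element of $\cS$ whose Schur sequence is $a$, stopped at its first term of modulus one. The map $\cU$ is onto $\cS$. By \eqref{LR}, it is continuous for the product topology.
\end{rem}

\section{Finite descents and multiple-end solutions}\label{S6}

\subsection{Finite descents}
We first solve the chain explicitly when it reaches a vacuum. The evolution of the weights $\mu_j$ below is the usual one for Schur flows, see \cite{Go}.

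\begin{prop}\label{Pfin}
Let $u\in\cS$ with $1\le N:=N(u)<\infty$. There are distinct unit vectors $e_1,\dots,e_{2N}$, forming $N$ antipodal pairs, and numbers $\kappa_j>0$ such that
\begin{equation}\label{tau}
\cos^2\frac u2=\Delta\log\tau,\qquad
\tau(z):=\sum_{\substack{S\subset\{1,\dots,2N\}\\|S|=N}}\ \prod_{j\in S}\kappa_j\exp(e_j\cdot z)\prod_{\substack{j,k\in S\\j<k}}|e_j-e_k|^2 .
\end{equation}
Moreover, $u$ has $2N$ ends.
\end{prop}

\begin{proof}
{\bf Step 1. The spectral points.} The functions $\al_N$ and $\omega:=\al_{-N}$ are constants of modulus one. By Theorem \ref{Tschur}, $B(z,\la):=\la f_{1-N}(z,\la)$ is a Blaschke product of degree $2N$ in $\la$. It is obtained from $\al_N$ by finitely many steps of \eqref{schur}, so it is smooth and holomorphic in $\la$ near $\R^2\times\overline\D$. With $\zeta=\al_{1-N}$, Lemma \ref{Lric} gives
\begin{equation}\label{eqB}
\pa B=(\omega+B)(\la-\bar\zeta B),\qquad\la\,\db B=-\bar\omega\,(\omega+B)(B-\la\zeta).
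\end{equation}
Both right sides contain the factor $\omega+B$. Hence the $2N$ distinct roots $\la_j\in\T$ of $B(z,\la)=-\omega$ do not depend on $z$.

\medskip
{\bf Step 2. Antipodal symmetry.} We work at $z=0$. A point $\la\in\T$ is one of the $\la_j$ exactly when there are $g_{1-N},\dots,g_N\in\T$ with
\begin{equation}\label{eig}
g_N=a_N,\qquad g_n=\frac{a_n+\la g_{n+1}}{1+\bar a_n\la g_{n+1}}\quad(|n|<N),\qquad\la g_{1-N}=-a_{-N}.
\end{equation}
Put $h_n=(-1)^{n+1}\overline{\la g_{1-n}}$. The middle relation at the index $-n$ reads $\la g_{1-n}=(g_{-n}-a_{-n})/(1-\bar a_{-n}g_{-n})$. We conjugate it, and use \eqref{sym} together with $\bar g_{-n}=(-1)^n\la h_{n+1}$. This gives
\[
h_n=\frac{a_n-\la h_{n+1}}{1-\bar a_n\la h_{n+1}}\qquad(|n|<N).
\]
By \eqref{sym} we also have $h_N=a_N$ and $-\la h_{1-N}=-a_{-N}$. So $(h_n)$ satisfies \eqref{eig} with $-\la$ in place of $\la$. The unit vectors $e_j:=-\bar\la_j$ therefore form antipodal pairs.

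\medskip
{\bf Step 3. Proof of \eqref{tau}.} We apply Theorem \ref{Tschur}(2) to $-\bar\omega f_{1-N}$, whose parameters are $\gamma_k=-\bar\omega\al_{k+1-N}$. Comparing residues gives $\mu_j(z)=1/|B'(z,\la_j)|$, where the prime denotes $\pa_\la$. Differentiating \eqref{eqB} in $\la$ at $\la_j$, we find
\[
\pa B'=(\la_j+\bar\zeta\omega)B',\qquad\db B'=(\bar\la_j+\zeta\bar\omega)B' .
\]
Hence $\pa\log\mu_j=-\la_j-\bar\zeta\omega$. Since $\pa(e_j\cdot z)=-\la_j$, it follows that $\mu_j(z)=\kappa_j\exp(e_j\cdot z)$ with $\kappa_j=\mu_j(0)$, up to a positive factor independent of $j$. This factor cancels in $D_{N+1}D_{N-1}/D_N^2$, and we drop it.

The moments then satisfy $\pa c_k=-c_{k+1}$ and $\db c_k=-c_{k-1}$, so that $D_k=\det(\pa^p\db^qc_0)_{0\le p,q<k}$. The Desnanot-Jacobi identity gives $D_{N+1}D_{N-1}=D_N\,\pa\db D_N-\pa D_N\,\db D_N$. Consequently
\[
\cos^2\frac u2=\rho_0=1-|\gamma_{N-1}|^2=\Delta\log D_N .
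\]
Finally $D_N=\tau$, by the Cauchy-Binet and Vandermonde formulas.

\medskip
{\bf Step 4. Behavior at infinity.} The function $\tau$ is a sum of terms $C_S\exp(p_S\cdot z)$, with $C_S>0$ and $p_S=\sum_{j\in S}e_j$. Fix a unit vector $\nu$, and let $\tau_0$ be the sum of the terms for which $p_S\cdot\nu$ is maximal. In a narrow cone around $\nu$, the function $\tau/\tau_0-1$ and its derivatives are $O(e^{-\delta|z|})$. Hence $\cos^2(u/2)=\Delta\log\tau_0+O(e^{-\delta|z|})$ there.

Suppose that $\nu$ is orthogonal to no $e_j$. Then the only maximizer is $S=\{j:e_j\cdot\nu>0\}$. Thus $\Delta\log\tau_0=0$, and the first case of \eqref{ends} holds.

For the remaining $2N$ directions, $\nu$ is orthogonal to exactly one pair $\pm e_j$. There are two maximizers, and their vectors $p_S$ differ by $2e_j$. So $\Delta\log\tau_0=\sech^2s=\cos^2(H(s)/2)$, where $s=e_j\cdot z-b$ for some $b\in\R$. With $t=\nu\cdot z$, we get
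\[
|u|=|H(s)|+O(e^{-\delta t/2})
\]
in the cone. For large $t$, the function $u$ thus has a constant sign in each of the two regions $\pm s>e^{-\delta t/4}$ of the cone. If the two signs were equal, the second difference of $u$ in $s$ at $s=0$, with a fixed step $h>0$, would tend in modulus to $2H(h)$ as $t\to\infty$. This is impossible for small $h$, because $D^2u$ is bounded and $H'(0)=2$. So the signs are opposite, and the second case of \eqref{ends} holds.
\end{proof}

\subsection{Infinite descents}
The converse follows from the Toda equation, by an averaging argument like the one behind the defect relations of Nevanlinna theory.

\begin{prop}\label{Pinf}
If $u\in\cS$ and $N(u)=\infty$, then $E_R(u)/R\to\infty$ as $R\to\infty$.
\end{prop}

\begin{proof}
Otherwise, by monotonicity, $E_R(u)\le\Lambda R$ for some $\Lambda$ and all $R>0$. Let $m(R)$ be the mean of $\log\rho_0$ over $B_R(0)$. We estimate $m(R)$ in two incompatible ways.

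\medskip
{\bf Step 1. Lower bound.} All the $\rho_n$ are positive. For an integer $M\ge1$, put $U=\sum_{|n|<M}(M-|n|)\log\rho_n$. Then $U\le M\log\rho_0$, and by \eqref{toda},
\[
\Delta U=\rho_M+\rho_{-M}-2\rho_0\ge-2\rho_0=-W(u).
\]
The derivative in $r$ of the mean of $U$ over $\pa B_r(0)$ is therefore at least $-E_r(u)/(2\pi r)\ge-\Lambda$. Hence $M\,m(R)\ge U(0)-\Lambda R$. Since $M$ is arbitrary,
\begin{equation}\label{low}
\liminf_{R\to\infty}m(R)/R\ge0 .
\end{equation}

\medskip
{\bf Step 2. Upper bound.} Let $K=\{|u|\le\pi/2\}$. Since $|\nabla u|\le2$, there is $c_0>0$ such that $E(u;B_1(z))\ge c_0$ for all $z\in K$. By monotonicity, $E(u;B_r(z))\ge c_0r$ for $z\in K$ and $r\ge1$.

For small $\varepsilon>0$, the disc $B_R(0)$ contains at least $c_1\varepsilon^{-2}$ disjoint discs of radius $2\varepsilon R$, with $c_1>0$ an absolute constant. Let $R\ge1/\varepsilon$. If $K$ met all the concentric discs of radius $\varepsilon R$, we would have $E_R(u)\ge c_0c_1R/\varepsilon$. We fix $\varepsilon$ so small that this exceeds $\Lambda R$. Then $B_R(0)$ contains a disc of radius $\varepsilon R$ which avoids $K$.

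In that disc, $q=\pi-|u|$ lies in $(0,\pi/2)$ and satisfies $\Delta q=\sin q\ge2q/\pi$. By the comparison principle, $q\le Ce^{-c\varepsilon R}$ in the concentric disc of half the radius. Now $\rho_0=\sin^2(q/2)$ there, and $\log\rho_0\le0$ everywhere. Thus $m(R)\le C-c'\varepsilon^3R$ with $c'>0$, which contradicts \eqref{low}.
\end{proof}

\begin{cor}\label{Cends}
Let $u\in\cS$ and let $N\ge1$ be an integer. Then $u$ has $2N$ ends if and only if $N(u)=N$.
\end{cor}

\begin{proof}
One implication is Proposition \ref{Pfin}. If $u$ has $2N$ ends, then $u$ is not a vacuum, and $N(u)<\infty$ by \eqref{linear} and Proposition \ref{Pinf}. By Proposition \ref{Pfin}, $u$ has $2N(u)$ ends, so $N(u)=N$.
\end{proof}

\section{Classification. Proof of Theorem \ref{MT1}}\label{S7}

It remains to assemble the chain into a single BT with parameter. Let $u\in\cS$ with $|u|<\pi$, and let $f_1$ be the Schur function with parameters $\al_1,\al_2,\dots$. We define
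\begin{equation}\label{defv}
t:=\tan\frac u4,\qquad m:=\frac{t+\la f_1}{1+t\la f_1},\qquad v:=4\arctan m .
\end{equation}
For each $z$, $m(z,\cdot)$ is the Schur function with parameters $t(z),\al_1(z),\al_2(z),\dots$. Recall that $4\arctan$ maps $\D$ conformally onto the strip $|\re v|<\pi$. For $u\equiv\pm\pi$ we put $m\equiv\pm1$ and $v\equiv\pm\pi$.

\begin{lem}\label{Lv}
The function $v$ is smooth, holomorphic in $\la\in\D$, equal to $u$ at $\la=0$, and solves \eqref{bt}.
\end{lem}

\begin{proof}
Only \eqref{bt} needs to be checked. This is done in Appendix \ref{AppB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
{\bf Step 1. Existence and uniqueness of $v$.} Existence and the bound $|\re v|\le\pi$ follow from Lemma \ref{Lv}. Write any solution as $v=u+\sum_{k\ge1}v_k\la^k$. The second equation in \eqref{bt} gives $v_1=-2\db u$. For $k\ge2$ it expresses $v_k+\db v_{k-1}$ as a polynomial in $v_1,\dots,v_{k-1}$. So $v$ is unique, and each $v_k$ is a universal polynomial in the derivatives of $u$.

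\medskip
{\bf Step 2. Proof of (1).} The map $u\mapsto\xi_u$ is the composition of the following bijections.
\begin{itemize}
\item By Theorem \ref{MT2}, $u\mapsto(a_n)_{n\ge0}$ maps $\cS$ onto the Schur sequences with real first term.
\item Replacing $a_0=\sin(u(0)/2)$ by $\tan(u(0)/4)$ is a bijection of this set of sequences.
\item By Theorem \ref{Tschur}(1), the new sequence corresponds to a Schur function $m(0,\cdot)$, which is arbitrary except that it is real at $\la=0$.
\item Applying $4\arctan$ gives all holomorphic functions $F=v(0,\cdot)$ on $\D$ with $|\re F|\le\pi$ and $F(0)\in\R$. By the open mapping theorem, $|\re F|$ reaches $\pi$ only when $F\equiv\pm\pi$.
\item By Fatou's theorem and the Poisson formula, taking the boundary values of $\re F$ is a bijection from these functions onto $\cB$.
\end{itemize}
Up to fixed factors and conjugation, the Fourier coefficients of $\xi_u$ are $u(0)$ and the $v_k(0)$. By Step 1 they depend continuously on $u\in\cS$. Hence $u\mapsto\xi_u$ is a continuous bijection from a compact space onto a Hausdorff space, and so it is a homeomorphism.

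\medskip
{\bf Step 3. Proof of (2).} By Corollary \ref{Cends} and Theorem \ref{Tschur}(1), $u$ has $2N$ ends if and only if $m(0,\cdot)$ is a Blaschke product of degree $N$. Such a product restricts to a covering of $\T$ of degree $N$. On $\T\setminus\{\pm i\}$ we have $\re(4\arctan m)=\pi\operatorname{sign}(\re m)$. So $\xi_u$ takes the values $\pm\pi$ and has exactly $2N$ jumps.

Conversely, suppose that $\xi_u$ is such a step function, and let $\zeta_1,\dots,\zeta_{2N}\in\T$ be the corresponding jump points in cyclic order. The Schwarz formula shows that $e^{iF/2}$ is a constant multiple of $\prod_k(1-\la/\zeta_k)^{\pm1}$, with alternating exponents. This is a rational function of degree $N$, and $e^{iF/2}=(1+im)/(1-im)$. Hence $m(0,\cdot)$ is rational of degree $N$. It has modulus one on $\T$, because $|\re F|=\pi$ there. So it is a Blaschke product of degree $N$.
\end{proof}

\subsection{Proof of Corollaries \ref{MT3} and \ref{MT4}}
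Corollary \ref{MT3} is the combination of Theorem \ref{MT2}(1) and Corollary \ref{Cends}.

For Corollary \ref{MT4}, let $u_N$ be the solution with Schur sequence $(a_0,\dots,a_{N-1},1)$. It has $2N$ ends. Its two-sided data agree with those of $u$ for $|n|<N$, so \eqref{LR} gives \eqref{approx}. Thus every solution with $N(u)=\infty$ is a limit of multiple-end solutions, and the vacua are limits of kinks. This proves density.

By Remark \ref{RU} and Corollary \ref{Cends}, $\cU$ induces a continuous bijection from $(-1,1)\times\D^{N-1}\times\T$ onto the set of solutions with $2N$ ends. Its inverse is continuous, because on this set $a_0,\dots,a_N$ are continuous functions of the derivatives of $u$ at the origin. \qed

\subsection{Proof of Corollary \ref{MT5}}
(1) Choose $1=R_0<R_1<\cdots$ tending to infinity, with $g(R_{N-1})\ge N$. Put $a_0=0$. Suppose that $a_0,\dots,a_{N-1}$ have been chosen, and let $u_N$ have the sequence $(a_0,\dots,a_{N-1},1)$.

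By Remark \ref{RU} and compactness, $\cU(a_0,\dots,a_{N-1},a_N,\dots)$ tends to $u_N$ as $a_N\to1$, uniformly in the later terms. We may thus fix $a_N\in(0,1)$ so that every solution $u$ whose sequence begins with $a_0,\dots,a_N$ satisfies $E_R(u)\le E_R(u_N)+1$ for $R\le R_N$.

Let $u$ be the solution given by the resulting infinite sequence. For $R_{N-1}\le R\le R_N$, estimate \eqref{linear} gives $E_R(u)\le16NR+1\le17Rg(R)$. The Morse index of $u$ is infinite, by Proposition \ref{Pinf} and Theorem \ref{index}.

\medskip
(2) The support is $\cS$ because $\cU$ is continuous and onto. By \eqref{symm}, rotations about the origin and the reflection $z\mapsto\bar z$ act on the data by $a_n\mapsto e^{in\phi}a_n$ and $a_n\mapsto\bar a_n$. Both maps preserve the law.

For translations, let $M\ge2$ be even, and consider the $2M$-periodic sequences in $\D$ that satisfy \eqref{sym}. They have the coordinates
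\[
(a_0,\dots,a_M)\in(-1,1)\times\D^{M-1}\times(-1,1).
\]
By \eqref{symm} and uniqueness, the flows of $X$ and $Y$ preserve this set. The $n$-th component of each field is $\rho_n$ times a function that does not depend on $a_n$. Hence the measure $\prod_{n=0}^M\rho_n^{-1}da_n$ is invariant, where $da_n$ is Lebesgue measure on $(-1,1)$ or on $\D$.

By \eqref{rho}, the sum of $\pa\log\rho_n$ over a period telescopes to zero. So $\rho_0\rho_M\prod_{n=1}^{M-1}\rho_n^2$ is conserved. Multiplying the invariant measure by the power $\beta/2$ of this quantity, we obtain after normalization an invariant product probability measure. Under it, $a_0,\dots,a_{M-1}$ have the laws in the statement.

The corresponding random solution is therefore translation invariant in law. We realize it with the same variables $a_0,\dots,a_{M-1}$ as $u$. By \eqref{LR}, it converges to $u$ locally uniformly as $M\to\infty$, for every sample. Hence the law of $u$ is translation invariant. \qed

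\appendix

\section{Proof of Lemma \ref{Lric}}\label{AppA}

The relation $f_n=(\al_n+\la f_{n+1})/(1+\bar\al_n\la f_{n+1})$ holds for all $n$, including when $|\al_n|=1$. By induction, every Taylor coefficient of $f_n$ in $\la$ is a polynomial in the $\al_k$ and $\bar\al_k$, and is therefore smooth in $z$. We first prove \eqref{ric} as an identity between formal power series in $\la$. Put
\[
P_n=\pa f_n-(\al_{n-1}+\la f_n)(1-\bar\al_nf_n),\qquad
Q_n=\la\,\db f_n+(f_n-\al_n)(1+\la\bar\al_{n-1}f_n).
\]
Fix $n$, and write $(a,b,c)=(\al_{n-1},\al_n,\al_{n+1})$, $\rho=\rho_n$, $f=f_n$, $g=f_{n+1}$, $w=\la g$ and $q=1+\bar bw$. Then
\[
f=\frac{b+w}q,\qquad1-\bar bf=\frac\rho q,\qquad f-b=\frac{\rho w}q ,
\]
and for $D=\pa$ or $D=\db$,
\[
q^2Df=q\,Db+\rho\,Dw-(b+w)\,w\,D\bar b .
\]

For $D=\pa$ we use $\pa b=\rho a$, $\pa\bar b=-\rho\bar c$ and $\pa w=(b+w)(\la-\bar cw)+\la P_{n+1}$. We obtain
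\[
q^2\pa f=\rho\big(aq+\la(b+w)+\la P_{n+1}\big),\qquad\text{that is,}\qquad P_n=\la\rho q^{-2}P_{n+1}.
\]
For $D=\db$ we use $\db b=-\rho c$, $\db\bar b=\rho\bar a$ and $\db w=-(g-c)q+Q_{n+1}$. We obtain
\[
\la q^2\db f=-\rho w\big(q+\la\bar a(b+w)\big)+\la\rho Q_{n+1},\qquad\text{that is,}\qquad Q_n=\la\rho q^{-2}Q_{n+1}.
\]
Iterating, we see that $P_n$ and $Q_n$ are divisible by every power of $\la$. Hence they vanish.

The right sides of \eqref{ric} are holomorphic in $\D$ and bounded by $4$. So the Taylor coefficients of $f_n$ and their gradients in $z$ are uniformly bounded. It follows that $f_n$ is $C^1$ on $\R^2\times\D$ and that \eqref{ric} holds pointwise. Since $(f_n-\al_n)/\la=\rho_nf_{n+1}/(1+\bar\al_n\la f_{n+1})$, the equations \eqref{ric} give smoothness by induction. \qed

\section{Proof of Lemma \ref{Lv}}\label{AppB}

The cases $u\equiv\pm\pi$ are immediate, so let $|u|<\pi$. Put $b=\sin(u/2)$, $k=\cos(u/2)$, $p=e^{iu/2}$ and $w=\la f_1$. Then $\al_0=b$ and $\al_1=-\db u/(2k)$. Lemma \ref{Lric} with $n=1$ gives
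\begin{equation}\label{eqw}
4k\,\pa w=(b+w)(4k\la+2w\,\pa u),\qquad
4k\la\,\db w=-(1+bw)(4kw+2\la\,\db u).
\end{equation}
Since $p=(1+it)/(1-it)$, definition \eqref{defv} becomes
\[
e^{iv/2}=\frac{p+iw}{1-ipw}.
\]
We have $(p+iw)(1-ipw)=pG$ with $G:=1+2bw+w^2$, and $G\ne0$ because $|w|<1$. Using $1+p^2=2kp$ and $p^2-1=2ibp$, we find
\begin{equation}\label{sines}
\sin\Big(\frac{v+u}2\Big)=\frac{2k(b+w)}G,\qquad
\sin\Big(\frac{v-u}2\Big)=\frac{2kw(1+bw)}G .
\end{equation}
Logarithmic differentiation of $e^{iv/2}$ gives $G\,Dv=(1-w^2)Du+4k\,Dw$ for $D=\pa,\db$. Together with \eqref{eqw}, this yields
\begin{align*}
G\,\pa(v-u)&=-2w(b+w)\pa u+4k\,\pa w=4k\la(b+w),\\
\la G\,\db(v+u)&=2\la(1+bw)\db u+4k\la\,\db w=-4kw(1+bw).
\end{align*}
In view of \eqref{sines}, these are the two equations \eqref{bt}. \qed

\begin{thebibliography}{99}

\bibitem{AL} M. J. Ablowitz and J. F. Ladik, \emph{Nonlinear differential-difference equations}, J. Math. Phys. 16 (1975), 598--603.

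\bibitem{AM} M. A. Alejo and C. Mu\~noz, \emph{Dynamics of complex-valued modified KdV solitons with applications to the stability of breathers}, Anal. PDE 8 (2015), 629--674.

\bibitem{AC} L. Ambrosio and X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000), 725--739.

\bibitem{BP} I. V. Barashenkov and D. E. Pelinovsky, \emph{Exact vortex solutions of the complex sine-Gordon theory on the plane}, Phys. Lett. B 436 (1998), 117--124.

\bibitem{CGS} L. Caffarelli, N. Garofalo and F. Seg\`ala, \emph{A gradient bound for entire solutions of quasi-linear equations and its consequences}, Comm. Pure Appl. Math. 47 (1994), 1457--1473.

\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES 137 (2023), 245--342.

\bibitem{DFP} H. Dang, P. C. Fife and L. A. Peletier, \emph{Saddle solutions of the bistable diffusion equation}, Z. Angew. Math. Phys. 43 (1992), 984--998.

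\bibitem{dKP} M. del Pino, M. Kowalczyk and F. Pacard, \emph{Moduli space theory for the Allen-Cahn equation in the plane}, Trans. Amer. Math. Soc. 365 (2013), 721--766.

\bibitem{dKPW} M. del Pino, M. Kowalczyk, F. Pacard and J. Wei, \emph{Multiple-end solutions to the Allen-Cahn equation in $\R^2$}, J. Funct. Anal. 258 (2010), 458--503.

\bibitem{GS} F. Gesztesy and B. Simon, \emph{The xi function}, Acta Math. 176 (1996), 49--71.

\bibitem{GG} N. Ghoussoub and C. Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. 311 (1998), 481--491.

\bibitem{Go} L. Golinskii, \emph{Schur flows and orthogonal polynomials on the unit circle}, Sb. Math. 197 (2006), 1145--1165.

\bibitem{GM} T. Grava and G. Mazzuca, \emph{Generalized Gibbs ensemble of the Ablowitz-Ladik lattice, circular $\beta$-ensemble and double confluent Heun equation}, Comm. Math. Phys. 399 (2023), 1689--1729.

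\bibitem{KLP} M. Kowalczyk, Y. Liu and F. Pacard, \emph{The space of 4-ended solutions to the Allen-Cahn equation in the plane}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 761--781.

\bibitem{KLW} M. Kowalczyk, Y. Liu and J. Wei, \emph{Singly periodic solutions of the Allen-Cahn equation and the Toda lattice}, Comm. Partial Differential Equations 40 (2015), 329--356.

\bibitem{LW} Y. Liu and J. Wei, \emph{Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane}, Rev. Mat. Iberoam. 38 (2022), 355--432.

\bibitem{Ma} V. A. Marchenko, \emph{The Cauchy problem for the KdV equation with non-decreasing initial data}, in: What is integrability?, Springer, 1991, 273--318.

\bibitem{Mo1} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{Mo2} L. Modica, \emph{Monotonicity of the energy for entire solutions of semilinear elliptic equations}, in: Partial differential equations and the calculus of variations, Vol. II, Birkh\"auser, 1989, 843--850.

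\bibitem{MP} C. Mu\~noz and J. M. Palacios, \emph{Nonlinear stability of 2-solitons of the sine-Gordon equation in the energy space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019), 977--1034; arXiv:1801.09933.

\bibitem{Si} B. Simon, \emph{Orthogonal polynomials on the unit circle. Part 1}, Amer. Math. Soc. Colloq. Publ. 54, 2005.

\bibitem{V1} V. E. Vekslerchik, \emph{An $O(3,1)$ nonlinear $\sigma$-model and the Ablowitz-Ladik hierarchy}, J. Phys. A 27 (1994), 6299--6313.

\bibitem{V2} V. E. Vekslerchik, \emph{The 2D Toda lattice and the Ablowitz-Ladik hierarchy}, Inverse Problems 11 (1995), 463--479.

\bibitem{WW} K. Wang and J. Wei, \emph{Finite Morse index implies finite ends}, Comm. Pure Appl. Math. 72 (2019), 1044--1119.

\end{thebibliography}

\end{document}
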